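\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\mni}{\medskip\noindent}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\OO}{\mc{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\wC}{\widetilde{C}}
\newcommand{\wO}{\widetilde{\OO}}
\newcommand{\wG}{\widehat{G}}
\newcommand{\vp}{\varpi}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}

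\title{Rational Simple Connectedness of Wonderful Compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Jong, He and Starr deduced the split case of Serre's Conjecture II over function fields of surfaces from rational simple connectedness of $G/P$. Starr identified the analogous geometry on the wonderful compactification of a simply connected group $G$ as the missing step in a type-free proof for all groups. We prove that this compactification is rationally simply connected, for every $G$, for curves of every genus, and for every twisted form, and we construct very twisting scrolls. This gives the type-free proof in characteristic $0$, with weak approximation, over the function field of a curve over any field whose rationally connected varieties have rational points.
\end{abstract}

\maketitle

\section{Statement of Results} \label{sec-results}

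\mni
Theorems \ref{thm-RSC} and \ref{thm-twist} concern families of curves on a compactified semisimple group. Theorem \ref{thm-main}, the main result, treats all torsors over the function field of a curve, and Theorem \ref{thm-Serre} turns it into rational points. Every field has characteristic $0$. An irreducible variety, complete or not, is \textbf{rationally connected} if a smooth projective model is so over the algebraic closure.

\begin{conj}[Serre's Conjecture II] \cite{Serre} \label{conj-II}
Over a perfect field of cohomological dimension $\leq 2$, every torsor for a simply connected, semisimple group has a rational point.
\end{conj}

\begin{thm}\cite{CTGP}, \cite{dJHS} \label{thm-known}
Conjecture \ref{conj-II} holds for the function field of a surface over an algebraically closed field.
\end{thm}

\mni
For split groups the proof in \cite{dJHS} is geometric and uniform. The general case goes through the classification of semisimple groups, one type at a time. A uniform proof needs to work with the group itself, since a non-split group may have no proper parabolic subgroup.

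\begin{defn}[Wonderful compactification] \label{defn-wonderful}
Let $G$ be a simply connected, semisimple, complex group with simple roots $\alpha_1,\dots,\alpha_r$, fundamental weights $\omega_i$, and fundamental coweights $\omega_i^\vee$. Denote by $n_i$ the least positive integer such that
$$
\lambda_i := n_i\omega_i^\vee
$$
is a cocharacter of $G$. The normalization in $G$ of the wonderful compactification \cite{DP} of the adjoint group has quotient singularities. The \textbf{wonderful compactification} $\wG$ is the associated orbifold, cf. \cite{MT}. Its boundary has components $D_1,\dots,D_r$.

\noindent
A map from a curve to $\wG$ is \textbf{transversal} if it meets the boundary only transversally, and only at points that lie on a single $D_i$. Equivalently, at each pole, with uniformizer $\vp$ and complete local ring $\OO$, the map belongs to one of the double cosets
$$
G(\OO)\,\lambda_i(\vp)^{-1}\,G(\OO).
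$$
Such a pole has \textbf{type} $i$. Transversal maps avoid the orbifold points.
\end{defn}

\begin{ques}[Starr] \cite[Section 2.2]{Starr} \label{ques-Starr}
Does $\wG$ have very twisting ruled surfaces? Can the method of rational simple connectedness, applied to $\wG$, prove Theorem \ref{thm-known} for all groups at once?
\end{ques}

\begin{thm}[Rational simple connectedness] \label{thm-RSC}
Let $C$ be a connected, smooth, projective, complex curve, let $S\subset C$ be finite and nonempty, let $N\geq 1$, and fix a map to $G$ from the subscheme $N\cdot S$. There exists $m_0$ with the following properties.

\noindent
\textbf{1.}
For all invertible sheaves $L_1,\dots,L_r$ on $C$ of degrees $\geq m_0$, the variety of transversal maps $g:C\to \wG$ that extend the fixed map and satisfy $g^*\OO(D_i)\cong L_i$ is nonempty, irreducible, and rationally connected.

\noindent
\textbf{2.}
In particular, for $C=\PP^1$ and for every curve class having degree $\geq m_0$ on every $D_i$, the transversal rational curves of that class with the prescribed values along $S$ form an irreducible, rationally connected variety.
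\end{thm}

\mni
For a smooth variety $X$, let $\mc{M}$ be the space of $1$-pointed, free rational curves with irreducible domain. It has a smooth evaluation map $\ev:\mc{M}\to X$, with relative tangent bundle $T_\ev$, and a cotangent line bundle $\psi$. A \textbf{very twisting scroll} is a morphism $\zeta:\PP^1\to \mc{M}$ such that $\zeta^*T_\ev$ is ample, $\deg \zeta^*\psi\leq 0$, and $\ev\circ\zeta$ is free, cf. \cite{HS}, \cite{dJHS}.

\mni
For $G$ almost simple with highest root $\theta$, denote by $G_\theta=G\cup D$ the smooth equivariant embedding with one boundary orbit $D$, the divisor attached to the coroot $\theta^\vee$. It is open in $\wG$, except in type $A_r$ with $r\geq 2$, where it is open in a toroidal blowing up of $\wG$. A \textbf{line} is the closure in $G_\theta$ of a coset of a long root subgroup.

\begin{thm}[Very twisting scrolls] \label{thm-twist}
For every almost simple, simply connected $G$, the variety $G_\theta$ has a very twisting scroll whose fibers are deformations of lines.
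\end{thm}

\mni
The general form of Theorem \ref{thm-RSC} allows an arbitrary ground field, an arbitrary form of the group, and arbitrary bad reduction.

\begin{notat} \label{notat-K}
Let $k$ be a field, let $C$ be a smooth, projective, geometrically connected $k$-curve, and set $K=k(C)$. For a closed point $x$, denote the completions by $\OO_x\subset K_x$ and a uniformizer by $\vp$. Let $G$ be a simply connected, semisimple $K$-group, and let $E$ be a right $G$-torsor. The \textbf{Dynkin cover}
$$
\pi:\wC\to C
$$
is the normalization of $C$ in the finite \'etale $K$-scheme of simple roots of $G$. It is usually disconnected. Over a geometric point $x$ of good reduction, its points are the pairs $y=(x,i)$ with $\alpha_i$ a simple root. The function $n_y:=n_i$ is locally constant on $\wC$.
\end{notat}

\begin{defn}[Transversal sections] \label{defn-sections}
A \textbf{marking} of $E$ consists of
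\begin{enumerate}
\item[(i)] a nonempty, finite set $S$ of closed points, with complement $C^o$,
\item[(ii)] extensions of $G$ and $E$ to a semisimple group scheme $\mc{G}$ and a $\mc{G}$-torsor $\mc{E}$ over $C^o$,
\item[(iii)] an integer $N\geq 1$ and, for every $x\in S$, a point $e_x\in E(K_x)$ and a parahoric $\OO_x$-model $\mc{G}_x$ of $G$.
\end{enumerate}
Denote by $\mc{K}_x$ the kernel of $\mc{G}_x(\OO_x)\to \mc{G}_x(\OO_x/\vp^N)$, and set $\wC^o=\pi^{-1}(C^o)$. A marking pulls back to every extension of $k$.

\noindent
Over an algebraically closed extension of $k$, a rational section $g$ of $\mc{E}$ is \textbf{transversal} if it belongs to $e_x\mc{K}_x$ at every point of $S$, and if every pole $x\in C^o$ has some type $i$ with respect to a trivialization over $\OO_x$. The \textbf{polar divisor} $P(g)$ on $\wC$ is the sum of these points $(x,i)$. For an invertible sheaf $L$ on $\wC$, denote by $Z_L$ the $k$-variety of transversal sections with $P(g)\in |L|$.
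\end{defn}

\mni
To construct $Z_L$, embed $\mc{E}$ in an affine space over $C^o$. The coordinates of a transversal section with polar divisor $P$ are sections of $\OO_C(q(S+\pi_*P))$, for a fixed $q\gg 0$. These form a vector bundle over $|L|$. The type of a pole is determined by its orders in the fundamental representations, so all of the conditions are locally closed. We give $Z_L$ the reduced structure. A $k$-point of $Z_L$ is a $K$-point of $E$.

\begin{thm}[Spaces of sections of torsors] \label{thm-main}
For every marked torsor there exists $m_0$ such that $Z_L$ is nonempty, geometrically irreducible, and rationally connected for every $L$ having degree $\geq m_0$ on every geometric component of $\wC$.
\end{thm}

\begin{defn} \label{defn-RCsolving}
A field $k$ is \textbf{RC solving} if every smooth, quasi-projective, geometrically irreducible, rationally connected $k$-variety has a $k$-point.
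\end{defn}

\mni
For $k_0$ algebraically closed, the function field of every $k_0$-curve is RC solving, by \cite{GHS} and \cite[IV.6.10]{Kollar}. So is $k_0((t))$, by \cite{CT} and the implicit function theorem.

\begin{thm}[Rational points] \label{thm-Serre}
\textbf{1.}
For every field $k$, if $E$ has a point over every $K_x$, then $E$ has a point over $k(Z)(C)$ for some geometrically irreducible, rationally connected $k$-variety $Z$.

\noindent
\textbf{2.}
If $k$ is RC solving, then every torsor for every simply connected, semisimple $K$-group $G$ has a $K$-point. Moreover, $G(K)$ is dense in $\prod_{x\in S}G(K_x)$ for every finite set $S$ of closed points.

\noindent
\textbf{3.}
In particular, Theorem \ref{thm-known} holds in characteristic $0$.
\end{thm}

\begin{rmk} \label{rmk-new}
The statement of Part 3 is not new. What is new is the geometry in Theorems \ref{thm-RSC}, \ref{thm-twist} and \ref{thm-main}, and the reduction in Part 1. The resulting proof of Parts 2 and 3 uses no classification of root systems or of forms, no theorem on norm residues, and no period-index theorem.
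\end{rmk}


\section{Approaches to rational simple connectedness and to Serre's conjecture} \label{sec-approaches}

\mni
The cohomological approach to Conjecture \ref{conj-II} begins with the theorem of Merkurjev and Suslin for inner forms of type $A$, \cite{Suslin}. Bayer-Fluckiger and Parimala treat the other classical groups, as well as $G_2$ and $F_4$, \cite{BP}. Gille and Chernousov treat many of the remaining exceptional groups, \cite{Gille}, \cite{Chernousov}. For function fields of surfaces, these results combine with de Jong's period-index theorem \cite{dJ} to settle every group without a factor $E_8$, \cite{CTGP}.

\mni
The geometric approach is due to de Jong and Starr, \cite{dJS}. Fiber the surface over a curve, so that its function field is $k(C)$ with $k$ the function field of a curve. A variety over $k(C)$ has spaces of sections over $C$, and these are $k$-varieties. If one of them is geometrically irreducible and rationally connected, then it has a $k$-point by \cite{GHS}. This is carried out for projective homogeneous spaces in \cite{dJHS} and \cite{Zhu}, where the rational curves in the spaces of sections come from very twisting scrolls. Rational simple connectedness of horospherical varieties is studied in the recent preprint \cite{Horo}.

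\mni
In \cite{Starr}, Starr obtains rational curves and rational surfaces from positivity of gravitational descendants. The part of that work about rational curves has since been extended to all Fano manifolds, for projective deformation partners, by Wu, \cite{Wu}. The part about surfaces is presented there as a first step toward Question \ref{ques-Starr}.

\subsection{The method} \label{ssec-method}

\mni
Our proof of Theorem \ref{thm-main} does not use scrolls. The variety $Z_L$ is defined over $k$, but the properties to be proved are geometric. So we may enlarge $k$ and choose Borel subgroups, even though these do not descend. A section then factors in the big cell as
$$
g=u^-\,\tau\, u^+.
$$
The factors $u^{\pm}$ have poles at the zeros $y$ of $\tau$, with residues $c^{\pm}_y$. If $t$ is an equation of the polar divisor, the residues satisfy
$$
c_y^+c_y^- = h_y\, t(y)^{n_y},
$$
with $h_y\neq 0$. Zeros and residues are familiar coordinates on spaces of monopoles, \cite{FKMM}, and relations of this shape appear in \cite{GKLO}.

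\mni
Given the residues, existence of $u^+$ and $u^-$ is a system of polynomial equations. Neither their number nor their degrees depend on $L$, whereas the number of variables grows with $L$. We solve the equations of $u^+$ for $c^+$, and then we solve the equations of $u^-$ for $t$. The second step is possible because the poles move. The main point is that both systems have large rank in the sense of Birch, \cite{Birch}. We prove this by letting the points $y$ collide in many separate clusters. In the limit, the leading forms become sums of polynomials in disjoint sets of variables, one set for each cluster.

\mni
We use two standard facts throughout. Smooth Fano varieties are rationally connected, \cite{Campana}, \cite{KMM}. An irreducible variety is rationally connected if it dominates a rationally connected variety with rationally connected general fiber, \cite{GHS}.

\subsection{Next steps} \label{ssec-next}

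\mni
We do not prove Conjecture \ref{conj-II} over $k(C)$ for every $k$ of cohomological dimension $1$. By Theorem \ref{thm-main}, what remains is to find a $k$-point on one of the rationally connected varieties $Z_L$. We also do not treat positive characteristic, since we use the exponential map and generic smoothness.


\section{Forms of large rank} \label{sec-forms}

\mni
In this section, $k$ is algebraically closed.

\begin{defn} \label{defn-rank}
Let $f=(f_1,\dots,f_M)$ be forms of positive degrees on a vector space $W$. Denote by $\Sing(f)$ the closed cone consisting of the origin and the points where $df_1,\dots,df_M$ are linearly dependent. The \textbf{rank} of $f$ is the codimension of $\Sing(f)$ in $W$.
\end{defn}

\mni
The condition $\rank(f)\geq s$ is open in the coefficients of $f$. The rank does not decrease under pullback by a linear surjection.

\begin{lem} \label{lem-RC}
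Let $F_1,\dots,F_M$ be polynomials on an affine space with translation space $W$. Assume that $\deg F_j\leq e_j$ with $1\leq e_j\leq e$, and let $f_j$ be the part of degree $e_j$. If $\rank(f)\geq Me+2$, then the zero locus of $F_1,\dots,F_M$ is irreducible of codimension $M$, and it is rationally connected.
\end{lem}

\begin{proof}
Let $Y\subset \PP(W\oplus k)$ be defined by the homogenized equations. Let $\Sigma\subset Y$ be the locus where their differentials are dependent. The part of $\Sigma$ at infinity is contained in $\PP(\Sing f)$, so $\Sigma$ has codimension $\geq Me+2$ in $\PP(W\oplus k)$. Every component of $Y$ has codimension $\leq M$. Thus $Y$ is a complete intersection that is smooth in codimension $1$. It is normal and connected, hence irreducible. The same dimension count shows that the zero locus of $f$ has codimension $M$ in $W$, so $Y$ is not contained in the hyperplane at infinity.

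\mni
A general linear subspace $\Lambda$ of dimension $Me+1$ misses $\Sigma$. Then $Y\cap \Lambda$ is a smooth complete intersection of positive dimension whose degrees add up to at most $Me$, so it is Fano. The variety of triples $(y_1,y_2,\Lambda)$ with $y_1\neq y_2$ in $Y\cap \Lambda$ is irreducible, and it dominates both $Y\times Y$ and the Grassmannian. Therefore two general points of $Y$ lie on an irreducible rational curve.
\end{proof}

\mni
We need the rank to remain large after a monomial substitution. Let $I$ be a finite set partitioned into \textbf{colors}, and let $n:I\to \ZZ_{>0}$ be constant on each color. A \textbf{system} on $k^I$ is a tuple $f$ of polynomials, each homogeneous in the variables of each color, with specified nonzero multidegrees. For $a\in k^I$, define forms on $k^I$ by
$$
f_a(z) := f\big((a_yz_y^{n_y})_{y\in I}\big).
$$

\begin{defn} \label{defn-robust}
For $s\geq 1$, the system $f$ is \textbf{$(s,n)$-robust} if the closed cone
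$$
\{a\in k^I : \rank(f_a)<s\}
$$
has codimension $\geq s$.
\end{defn}

\mni
By semicontinuity of dimension for families of cones, this is an open condition on $f$. It is unchanged by rescaling the variables or the polynomials.

\begin{lem} \label{lem-robust}
Let $f$ be a system on $k^D$ whose restriction to the coordinate subspace $k^I$ is $(s,n)$-robust, for some $I\subset D$.

\noindent
\textbf{1.}
Let $\rho:W\to k^D$ be a linear map whose projection to $k^I$ is surjective. Then the set of $a\in k^D$ with $\rank(f_a\circ\rho)<s$ has codimension $\geq s$. In particular, $f$ is $(s,n)$-robust.

\noindent
\textbf{2.}
If $n=1$, then $\rank(f)\geq s$.
\end{lem}

\begin{proof}
The set in Part 1 is a closed cone. For $a\in k^I$, the forms $f_a\circ \rho$ are the pullback of $(f|_{k^I})_a$ by a surjection. So the cone meets $k^I$ in codimension $\geq s$. Every component of a cone contains the origin, and thus the cone itself has codimension $\geq s$. For Part 2, take $\rho$ to be the identity, and choose $a$ outside the cone with all coordinates nonzero. Then $f_a$ differs from $f$ by a linear automorphism.
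\end{proof}

\begin{lem} \label{lem-diagonal}
Let $R:k^{I_0}\to V$ be a polynomial map to a vector space such that $R(0)=0$ and the image of $R$ spans $V$. Let $\Phi$ be a vector space of dimension $M$, with linear maps $\varphi\mapsto \varphi_l\in V^\vee$ for $l=1,\dots,\ell$. Assume that every nonzero $\varphi$ has $\varphi_l=0$ for at most $b$ indices $l$. Let $f$ be a system on $(k^{I_0})^\ell$ consisting of the polynomials
$$
(c_1,\dots,c_\ell)\mapsto \sum_{l=1}^{\ell} \langle \varphi_l, R(c_l)\rangle,
$$
as $\varphi$ runs over a basis of $\Phi$. If $\ell\geq 2s+b+M$, then $f$ is $(s,n)$-robust for every $n$.
\end{lem}

\begin{proof}
Given $a=(a_1,\dots,a_\ell)$, call $l$ \emph{full} if no coordinate of $a_l$ is zero. Outside a subset of codimension $\geq s$, there are at least $s+b+M$ full indices. Fix such an $a$.

\mni
At a nonzero point $z$ of $\Sing(f_a)$, there exists $\varphi\neq 0$ such that each $z_l$ is a critical point of
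$$
z_l\mapsto \langle \varphi_l,R(a_lz_l^n)\rangle.
$$
This polynomial is nonconstant when $l$ is full and $\varphi_l\neq 0$. So for each $\varphi$, these points $z$ form a set of codimension $\geq s+M$. Taking the union over $\PP(\Phi)$ gives $\rank(f_a)\geq s$.
\end{proof}


\section{Coordinates from the big cell} \label{sec-cell}

\mni
In this section and the next, $k$ is algebraically closed, and $E$ is a marked torsor. Denote by $\mc{G}'$ the automorphism group scheme of the $\mc{G}$-torsor $\mc{E}$, with generic fiber $G'$. It acts on $\mc{E}$ on the left. By the theorems of Tsen, Lang and Steinberg \cite{Steinberg}, the groups $G$ and $G'$ are quasi-split over $K$ and over every $K_x$.

\subsection{Auxiliary Borel subgroups}

\mni
Fix $x\in S$, and let $\wO_x$ be the completion of $\pi_*\OO_{\wC}$ at $x$. We recall the structure of the parahoric model, \cite[Sections 3.8 and 4.6]{BT2}. There are opposite Borel subgroups $B_x^-,B_x^+$ of $G_{K_x}$ such that the closures in $\mc{G}_x$ of their unipotent radicals and of their common torus are smooth, and the product of these three closures is open in $\mc{G}_x$. The closure of the torus is its connected N\'eron model. Since $G$ is simply connected, the fundamental weights identify this with the Weil restriction of $\Gm$ from $\wO_x$ to $\OO_x$. Every element of $\mc{K}_x$ lies in the open product. Thus
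\begin{equation} \label{eq-Iwahori}
\mc{K}_x = \exp(\mf{l}_x^-)\cdot (1+\vp^N\wO_x)\cdot \exp(\mf{l}_x^+),
\end{equation}
where $\mf{l}_x^{\pm}$ are lattices in the two nilpotent radicals that are stable under the N\'eron model.

\begin{defn} \label{defn-adapted}
A pair of Borel subgroups $B^-\subset G'$ and $B^+\subset G$ is \textbf{adapted} if, for every $x\in S$, the pair $(e_x^{-1}B^-e_x,B^+)$ is conjugate to $(B_x^-,B_x^+)$ under $\mc{K}_x$.
\end{defn}

\mni
An adapted pair extends to Borel subgroup schemes over $C^o$, with unipotent radicals $\mc{U}^-$ and $\mc{U}^+$. Since $C^o$ is affine, these contain maximal tori $\mc{T}'$ and $\mc{T}$. Let $\mc{Q}\subset \mc{E}$ consist of those $g$ such that $g^{-1}\mc{T}'g=\mc{T}$ and $g^{-1}B^-g$ is opposite to $B^+$. This is a $\mc{T}$-torsor, and multiplication
$$
\mc{U}^-\times_{C^o} \mc{Q}\times_{C^o} \mc{U}^+\to \mc{E}, \qquad (u^-,\tau,u^+)\mapsto u^-\tau u^+,
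$$
is an open immersion, the \textbf{big cell}. The fundamental weights identify $\mc{T}$ with the Weil restriction of $\Gm$ from $\wC^o$. So $\mc{Q}$ corresponds to an invertible sheaf $Q$ on $\wC^o$, and $\tau\in \mc{Q}(K)$ is a rational section of $Q$.

\mni
The cocharacters $\lambda_i$ define an endomorphism $\lambda$ of $\mc{T}$,
\begin{equation} \label{eq-lambda}
\lambda\big((t_i)_i\big)=\prod_i \lambda_i(t_i), \qquad \alpha_i(\lambda(t))=t_i^{n_i}.
\end{equation}
It acts on divisors of $\wC^o$ by $(x,j)\mapsto \sum_i \langle \omega_i,\lambda_j\rangle\,(x,i)$. These coefficients are nonnegative integers, and they are positive for $i=j$. Thus $\lambda(P)\geq P$ for every effective $P$.

\begin{defn} \label{defn-general}
A transversal section $g$ with polar divisor $P$ is in \textbf{general position} if it factors as $u^-\tau u^+$ over $K$, and the divisor of $\tau$ on $\wC^o$ equals $D-\lambda(P)$ with $D$ effective and $\pi_*(D+P)$ reduced.
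\end{defn}

\begin{prop} \label{prop-generic}
There exists an algebraically closed extension $k'/k$ and an adapted pair over $k'(C)$ such that every transversal section defined over $k$ is in general position.
\end{prop}

\begin{proof}
Let $\mc{F}\to C$ be a regular, projective model of the product of the varieties of Borel subgroups of $G'$ and $G$, equal over $C^o$ to the product of the flag bundles. The orbit map from $G$ to the variety of pairs of opposite Borel subgroups is smooth. By Hensel's Lemma, there exists $N'$ such that a section of $\mc{F}$ is adapted if it agrees to order $N'$ with $(e_xB_x^-e_x^{-1},B_x^+)$ at every $x\in S$. The same $N'$ works over extensions of $k$.

\mni
The generic fiber of $\mc{F}$ is $K$-rational, so there is a section with these jets. Attach very free curves in general fibers and smooth the resulting comb while fixing the jets, as in \cite[IV.6.10]{Kollar} and \cite{HT}. This gives a section with the same jets whose normal bundle $\mc{N}$ satisfies
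$$
H^1(C,\mc{N}(-N'S-x))=0 \quad \text{for every } x\in C.
$$
Thus there is a smooth, irreducible $k$-variety $H$ of adapted pairs such that the evaluation morphism $H\times C^o\to \mc{F}$ is smooth. Let $k'$ be an algebraic closure of $k(H)$, and take the generic pair.

\mni
Let $g$ be a transversal section over $k$, with polar divisor $P$. \'Etale locally on $C^o$, let $V_j$ be the fundamental representations. For a pair of Borel subgroups, let $v_j\in V_j$ span the line fixed by the second, and let $v_j^*\in V_j^\vee$ span the line fixed by the first. Up to a unit,
\begin{equation} \label{eq-minor}
\omega_j(\tau) = \langle v_j^*, g\,v_j\rangle.
\end{equation}
Over $C^o\setminus \pi(P)$, the product over $j$ of the right sides defines a reduced divisor in $\mc{F}$, the union of the Schubert divisors. Its singular locus has codimension $\geq 2$. At a pole of type $i$, the matrix of $g$ in $V_j$ has a pole of order exactly $\langle \omega_j,\lambda_i\rangle$. Highest weight vectors span $V_j$ and $V_j^\vee$. So \eqref{eq-minor} has a pole of that same order for every pair outside a proper closed subset of the fiber, which again has codimension $\geq 2$ in $\mc{F}$.

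\mni
All of these subvarieties are defined over $k$. Since the evaluation morphism is smooth, the generic pair avoids those of codimension $\geq 2$, and it meets the divisor transversally by generic smoothness. This is general position.
\end{proof}

\subsection{Local conditions}

\mni
Fix an adapted pair. For $y=(x,i)$ in $\wC^o$, denote by $\mf{n}_y^+$, resp. $\mf{n}_y^-$, the line of simple polar parts at $x$ with values in the root line of $\alpha_i$ in $\mathrm{Lie}\,\mc{U}^+$, resp. of $-\alpha_i$ in $\mathrm{Lie}\,\mc{U}^-$. For $c^{\pm}\in \mf{n}_y^{\pm}$, the cosets $\exp(c^+)\,\mc{U}^+(\OO_x)$ and $\mc{U}^-(\OO_x)\exp(-c^-)$ are independent of the lifts of $c^{\pm}$ to the root lines.

\begin{lem} \label{lem-local}
Let $g=u^-\tau u^+$ be a $K$-point of the big cell, and let $x\in C^o$. Split $\mc{G}$ over $\OO_x$, with root vectors $\mathsf{e}_i$, $\mathsf{f}_i$, and trivialize $\mc{E}$ by a point of $\mc{Q}(\OO_x)$. Let $\tau_0$ denote an element of $\mc{T}(\OO_x)$.

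\noindent
\textbf{1.}
If $\tau=\tau_0$, then $g$ is integral if and only if $u^{\pm}$ are integral.

\noindent
\textbf{2.}
If $\tau=\lambda_i(\vp)^{-1}\tau_0$, then $g$ has a pole of type $i$ if and only if $u^{\pm}$ are integral.

\noindent
\textbf{3.}
If $\tau=\alpha_i^\vee(\vp)\tau_0$, then $g$ is integral if and only if
$$
u^+\in \exp(b\,\mathsf{e}_i/\vp)\,\mc{U}^+(\OO_x), \qquad u^-\in \mc{U}^-(\OO_x)\exp(-b'\,\mathsf{f}_i/\vp),
$$
for constants $b,b'$ with $bb'\alpha_i(\tau_0)\equiv 1$ modulo $\vp$.
\end{lem}

\begin{proof}
In Parts 1 and 2, integrality of $u^{\pm}$ is clearly sufficient. Conversely, in both cases $\omega_j(\tau)^{-1}g$ acts integrally on $V_j$. It maps $v_j$ to $u^-v_j$. The orbit map $u\mapsto (uv_j)_j$ is a closed immersion of $\mc{U}^-$, so $u^-$ is integral. The dual argument applies to $u^+$.

\mni
For Part 3, let $L_i$ be the Levi subgroup with roots $\pm\alpha_i$, and let $U_i^{\pm}$ be the unipotent radicals of the two corresponding parabolic subgroups. The locus where the functions \eqref{eq-minor} are nonzero for all $j\neq i$ is $U_i^-\times L_i\times U_i^+$. Thus $g$ is integral if and only if its three factors in this decomposition are integral. The middle factor has the form
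$$
\exp(-b'\,\mathsf{f}_i/\vp)\,\tau\,\exp(b\,\mathsf{e}_i/\vp), \qquad b,b'\in K_x.
$$
The group $L_i$ is the semidirect product of $\mathbf{SL}_2$ and a subtorus. Move the component of $\tau_0$ in that subtorus to the left; this multiplies $b'$ by its value under $\alpha_i$. What is left is a product
$$
\begin{pmatrix} 1&0\\ -b'/\vp&1\end{pmatrix}
\begin{pmatrix} a\vp&0\\ 0&1/a\vp\end{pmatrix}
\begin{pmatrix} 1&b/\vp\\ 0&1\end{pmatrix}
=
\begin{pmatrix} a\vp&ab\\ -ab'&(1-a^2bb')/a\vp\end{pmatrix},
$$
with $a$ a unit. This is integral if and only if $b,b'\in \OO_x$ and $a^2bb'\equiv 1$.
\end{proof}

\mni
For $x\in S$, the point $e_x$ lies in the big cell, say $e_x=\delta_x^-q_x\delta_x^+$. Conjugation by $\delta_x^+$ carries the torus $e_x^{-1}B^-e_x\cap B^+$ to $\mc{T}_{K_x}$. So \eqref{eq-Iwahori} shows that $g$ belongs to $e_x\mc{K}_x$ if and only if
\begin{equation} \label{eq-atS}
u^-\in \delta_x^-\exp(\mf{u}_x^-), \qquad \tau\in q_x(1+\vp^N\wO_x), \qquad u^+\in \exp(\mf{u}_x^+)\,\delta_x^+,
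\end{equation}
for lattices $\mf{u}_x^{\pm}$ that are stable under the N\'eron model of $\mc{T}_{K_x}$. Here we identify $\mc{T}'$ with $\mc{T}$ by means of $\mc{Q}$. Extend $Q$ to $\wC$ by declaring each $q_x$ to be a generator. Use the lattices to extend $\mathrm{Lie}\,\mc{U}^{\pm}$ to vector bundles $\mf{u}^{\pm}$ on $C$.


\section{The unipotent equations} \label{sec-unipotent}

\mni
Let $\Pi$ be the set of components of $\wC$. The \textbf{color} of a point of $\wC$ is its component. Let $\mf{u}$ be one of the bundles $\mf{u}^{\pm}$, and drop the sign from the notation. The split subtorus $\Gm^{\Pi}$ of $\mc{T}$ preserves the lattices at $S$. So there is a grading by vector bundles on $C$,
$$
\mf{u}=\bigoplus_{0\neq\beta\in \ZZ_{\geq 0}^{\Pi}} \mf{u}_\beta,
$$
where $\beta$ counts the simple roots of each color in a root. Set $M(\mf{u})=h^1(C,\mf{u})$.

\mni
Let $D\subset \wC^o$ be a finite set on which $\pi$ is injective, and let $c\in \bigoplus_{y\in D}\mf{n}_y$. By Lemma \ref{lem-local} and \eqref{eq-atS}, the conditions on $u=u^+$, resp. on $u=(u^-)^{-1}$, have the common form
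\begin{equation} \label{eq-conditions}
\log(\gamma_x^{-1}u\,\delta_x^{-1})\in \mf{u}\otimes\OO_x \quad \text{for every } x\in C.
\end{equation}
Here $\gamma_x=\exp(c_y)$ if $x=\pi(y)$ with $y\in D$, and otherwise $\gamma_x=1$. The element $\delta_x$ is fixed, and it equals $1$ for $x\notin S$.

\subsection{The equations}

\mni
A collection of polar parts $p$ of $\mf{u}_\beta$ has a class $[p]\in H^1(C,\mf{u}_\beta)$, which vanishes if and only if $p$ comes from a rational section. Since $C^o$ is affine, we can choose a space of polar parts supported on $S$ that maps isomorphically to $H^1(C,\mf{u}_\beta)$. Let $\Gamma(p)$ be the rational section whose polar part differs from $p$ by an element of that space. Make it unique by a linear condition on its jets at $S$ that complements $H^0(C,\mf{u}_\beta)$. Then $\Gamma$ is linear, and $\Gamma(p)$ has polar part $p$ if $[p]=0$.

\mni
Applying $\Gamma$ to a simple pole at a variable point $x'$ gives a kernel on $C^o\times C^o$, regular away from the diagonal. In a local coordinate and a local frame,
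\begin{equation} \label{eq-kernel}
\Gamma(x,x')=\frac{dx'}{x-x'}\cdot \mathrm{id}+(\text{regular})\,dx'.
\end{equation}
Poles of higher order are obtained by differentiating in $x'$. Thus, for $p$ supported on $C^o$,
\begin{equation} \label{eq-residue}
\Gamma(p)(x)=\sum \Res_{x'}\Gamma(x,x')p(x').
\end{equation}

\mni
Write $\log u=\sum_\beta u_\beta$. By the Campbell-Hausdorff formula, the component of degree $\beta$ in \eqref{eq-conditions} equals $u_\beta-p_{\beta,x}$. Here $p_{\beta,x}$ is a Lie polynomial of degree $\beta$ in the components of $\log\gamma_x$, the components of $\log \delta_x$, and the $u_{\beta'}$ with $\beta'<\beta$. It vanishes if $\gamma_x=\delta_x=1$. So \eqref{eq-conditions} says that $u_\beta$ has polar part $p_\beta=(p_{\beta,x})_x$. For $w=(w_\beta)\in H^0(C,\mf{u})$, define recursively
\begin{equation} \label{eq-recursion}
u_\beta := \Gamma(p_\beta)+w_\beta, \qquad F_\beta(D,c,w):=[p_\beta]\in H^1(C,\mf{u}_\beta).
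\end{equation}
After choosing bases, $F=(F_\beta)$ consists of $M(\mf{u})$ scalar functions.

\begin{lem} \label{lem-equations}
\textbf{1.}
The solutions of \eqref{eq-conditions} are exactly the elements $\exp(\sum u_\beta)$ defined by \eqref{eq-recursion} for those $w$ with $F(D,c,w)=0$. Both $u_\beta$ and $F_\beta$ depend algebraically on $(D,c,w)$.

\noindent
\textbf{2.}
The function $F_\beta$ is a polynomial in $c$ whose monomials have multidegrees $\leq \beta$. Its part $f_\beta$ of multidegree $\beta$ is obtained from \eqref{eq-recursion} by setting $w=0$ and all $\delta_x=1$.

\noindent
\textbf{3.}
Denote the system $(f_\beta)$ by $f_D$. For $I\subset D$, the restriction of $f_D$ to those $c$ that are supported on $I$ equals $f_I$.
\end{lem}

\begin{proof}
Part 1 follows by induction on $\beta$ from the construction and \eqref{eq-residue}. For Part 2, the same induction shows that $u_\beta$ and $p_\beta$ have multidegrees $\leq\beta$ in $c$. A term that involves $w$ or $\log \delta_x$ has multidegree $<\beta$, since all degrees in $\mf{u}$ are nonzero. For Part 3, if $c_y=0$, then $\gamma_{\pi(y)}=1$.
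\end{proof}

\subsection{The model on the affine line}

\mni
Let $\mf{u}^0=\bigoplus_{\alpha>0}\mf{u}^0_\alpha$ be the split form of the Lie algebra, with generators $\mathsf{e}_i$. A \textbf{configuration} is a finite set of distinct points $z_j\in k$, $j\in I_0$, each labeled by a simple root $i(j)$. For $c\in k^{I_0}$, run the recursion \eqref{eq-recursion} with the kernel $dz'/(z-z')$, with $w=0$ and $\delta=1$, and with
$$
\gamma_{z_j}=\exp\big(c_j\mathsf{e}_{i(j)}/(z-z_j)\big).
$$
The result is the unique rational map $u^0(z)$ to $\exp(\mf{u}^0)$ that satisfies \eqref{eq-conditions} on the affine line and has $u^0(\infty)=1$. Define a polynomial map $R:k^{I_0}\to \mf{u}^0$ by
$$
\log u^0(z)=R(c)/z+O(z^{-2}), \qquad z\to \infty.
$$
Thus $R(c)$ is the sum of the residues of $\log u^0$.

\begin{lem} \label{lem-model}
There exists a configuration such that the image of $R$ spans $\mf{u}^0$.
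\end{lem}

\begin{proof}
Give $c_j$ the weight $\alpha_{i(j)}$. Then the component $R_\alpha$ is homogeneous of weight $\alpha$. So it suffices to make every $R_\alpha$ nonzero. Adding a point to the configuration keeps a nonzero component nonzero, since we can set the new coefficient equal to $0$.

\mni
Add a point $z_0$ with label $i$ and coefficient $c_0$. To first order in $c_0$, the new solution is $u^0(z)\exp(c_0\xi(z))$. The conditions at the old points say that $\xi$ is regular there. The condition at $z_0$ says that $\xi-\Ad(u^0)^{-1}\mathsf{e}_i/(z-z_0)$ is regular. Hence $\xi=\Ad(u^0(z_0))^{-1}\mathsf{e}_i/(z-z_0)$, and
$$
\frac{\partial R^{\text{new}}}{\partial c_0}\Big|_{c_0=0}=\Ad(u^0(z_0))^{-1}\mathsf{e}_i=\mathsf{e}_i-\frac{[R(c),\mathsf{e}_i]}{z_0}+O(z_0^{-2}).
$$
So $R^{\text{new}}_{\alpha_i}$ is nonzero. If $R_\alpha\neq 0$ and $\alpha+\alpha_i$ is a root, then $R^{\text{new}}_{\alpha+\alpha_i}$ is nonzero for general $z_0$, because $[\mf{u}^0_\alpha,\mathsf{e}_i]\neq 0$. Now use induction on the height.
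\end{proof}

\subsection{Collision}

\begin{prop} \label{prop-collision}
For every $s\geq 1$ and every $n:\Pi\to \ZZ_{>0}$, and for all $\nu\gg 0$, the system $f_I$ is $(s,n)$-robust for a general set $I$ consisting of $\nu$ points of each color.
\end{prop}

\begin{proof}
Robustness is open, and it passes to larger sets by Lemmas \ref{lem-robust} and \ref{lem-equations}. So it suffices to find one robust $I$, of any size, over an extension of $k$. We use $k((\epsilon))$.

\mni
Let $\Phi=H^0(C,\mf{u}^\vee\otimes\Omega_C)$, the Serre dual of $H^1(C,\mf{u})$. The components of $f_I$ are the functions
\begin{equation} \label{eq-pairing}
\langle \varphi,f_I\rangle=\sum_{x\in \pi(I)}\Res_x\Big\langle \varphi,\sum_\beta p_{\beta,x}\Big\rangle,
\end{equation}
for $\varphi$ in a graded basis of $\Phi$, where now $w=0$ and $\delta=1$. Let $b$ bound the number of zeros of a nonzero element of $\Phi$. Choose $\ell\geq 2s+b+M(\mf{u})$ distinct points $x_1,\dots,x_\ell$ of $C^o$. At each $x_l$, choose a uniformizer $\vp$ and a splitting of the group over $\OO_{x_l}$. Then $\varphi=(\varphi_l+O(\vp))\,d\vp$, with $\varphi_l\in (\mf{u}^0)^\vee$.

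\mni
Fix a configuration as in Lemma \ref{lem-model}. Near each $x_l$, use the coordinate $z=\vp/\epsilon$. Let $y_{l,j}$ be the point of $\wC$ over $z=z_j$ with label $i(j)$, and let $I$ be the set of all $y_{l,j}$. Use $\mathsf{e}_{i(j)}/(z-z_j)$ as a basis of $\mf{n}_{y_{l,j}}$, so that $c=(c_1,\dots,c_\ell)$ with $c_l\in k^{I_0}$.

\mni
The claim is that the Laurent expansions in $z-z_j$ of $u_\beta$ and of $p_\beta$ at $y_{l,j}$ have coefficients in $k[[\epsilon]][c]$, and that modulo $\epsilon$ they equal the corresponding expansions in the model with coefficients $c_l$. We use induction on $\beta$. The claim for $p_\beta$ follows from the claim in lower degrees, since $p_\beta$ is given by the same Lie polynomial as in the model. For $u_\beta$, use \eqref{eq-residue}. If $x$ and $x'$ are both near $x_l$, then \eqref{eq-kernel} becomes
$$
\Gamma(x,x')=\frac{dz'}{z-z'}\cdot\mathrm{id}+\epsilon\,(\cdots)\,dz'.
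$$
If they are near different points, then $\Gamma(x,x')=\epsilon\,(\cdots)\,dz'$. In both cases the omitted factor has entries in $k[z,z'][[\epsilon]]$. So modulo $\epsilon$, only the cluster at $x_l$ contributes to $u_\beta$ near $x_l$, and it contributes through the kernel of the model. This proves the claim.

\mni
Since $\varphi=\epsilon(\varphi_l+O(\epsilon))\,dz$ near $x_l$, the formula \eqref{eq-pairing} gives
$$
\epsilon^{-1}\langle \varphi,f_I\rangle\equiv\sum_{l=1}^{\ell}\langle \varphi_l,R(c_l)\rangle \pmod{\epsilon}.
$$
Thus $\epsilon^{-1}f_I$ is a system over $k[[\epsilon]]$ whose special fiber is $(s,n)$-robust, by Lemma \ref{lem-diagonal}. By openness, so is its generic fiber.
\end{proof}


\section{Proof of Theorem \ref{thm-main}} \label{sec-main}

\mni
We may assume that $k$ is algebraically closed. Choose $k'$ and an adapted pair as in Proposition \ref{prop-generic}. These do not depend on $L$. We will construct an irreducible, rationally connected $k'$-variety $\mc{Y}^o$ and a morphism
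$$
\mc{Y}^o\to Z_L\otimes_k k'
$$
whose image contains every section in general position. The image then contains $Z_L(k)$, which is dense. So the morphism is dominant, and the theorem follows. From now on, everything is over $k'$.

\subsection{The constants}

\mni
Set $M^{\pm}=h^1(C,\mf{u}^{\pm})$ and $M=M^++M^-$. Let $n:\Pi\to \ZZ_{>0}$ be the function of Notation \ref{notat-K}. Let $e$ be the maximum of $\sum_{\kappa\in\Pi} n_\kappa\beta_\kappa$ over the degrees $\beta$ that occur in $\mf{u}^{\pm}$, and set
$$
s=Me+2.
$$
By Proposition \ref{prop-collision}, there exists $\nu$ such that a general set $I$ of $\nu$ points of each color is \textbf{good}, meaning that $f_I^+$ is $(s,1)$-robust and $f_I^-$ is $(s,n)$-robust.

\mni
Let $L$ have large degree on every component. Write $L=\OO(P_0)$ with $P_0$ effective and supported on $\wC^o$, and set $L'=Q(\lambda(P_0))$. Since $\lambda(P_0)\geq P_0$, also $L'$ has large degree on every component. Let $\widetilde{S}$ be the divisor $\pi^*(N\cdot S)$. Choose $m_0$ so that $L'$ has degree $\geq (s+1)\nu$ on every component, and so that the sections of both $L$ and $L'$ surject onto their restrictions to $\widetilde{S}+A$, for every effective divisor $A$ of degree $\leq (s+1)\nu|\Pi|+2$.

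\subsection{The parameters}

\mni
Let $g=u^-\tau u^+$ be a section in general position with $P=P(g)\in |L|$. Choose $t\in H^0(\wC,\OO(P_0))$ with zero divisor $P$, regarded as a rational function, and set
$$
\Delta:=\tau\cdot\lambda(t).
$$
Then $\Delta$ is a section of $L'$ with zero divisor $D$. The restriction $j=t|_{\widetilde{S}}$ is a unit. The endomorphism $\lambda$ extends to the N\'eron models at $S$, so the middle condition in \eqref{eq-atS} becomes
\begin{equation} \label{eq-jet}
\Delta|_{\widetilde{S}}=q\cdot\lambda(j), \qquad q=(q_x)_{x\in S}.
\end{equation}
For $y\in D$, substitute $\tau=\Delta\cdot\lambda(t)^{-1}$ in Part 3 of Lemma \ref{lem-local}. By \eqref{eq-lambda}, and after trivializing the lines involved, the condition on the residues becomes
\begin{equation} \label{eq-coupling}
c_y^-=a_y\,t(y)^{n_y}, \qquad a_y:=h_y/c_y^+,
\end{equation}
where $h_y\neq 0$ depends algebraically on $\Delta$ and $y$, and does not depend on $t$.

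\mni
Accordingly, define a tower of smooth, irreducible varieties $\mc{A}_2\to \mc{A}_1\to \mc{A}_0$.
\begin{enumerate}
\item[(0)] A point of $\mc{A}_0$ consists of a unit $j$ on $\widetilde{S}$, elements $w^{\pm}\in H^0(C,\mf{u}^{\pm})$, and a section $\Delta$ of $L'$ satisfying \eqref{eq-jet} whose zero divisor $D$ has $\pi_*D$ reduced.
\item[(1)] A point of $\mc{A}_1$ adds $c^+\in \bigoplus_{y\in D}\mf{n}_y^+$, with every $c_y^+\neq 0$.
\item[(2)] A point of $\mc{A}_2$ adds a section $t$ of $L$ with $t|_{\widetilde{S}}=j$.
\end{enumerate}
The variety $\mc{A}_0$ is a dense open in an affine bundle over the group of units $j$, so it is rational. Indeed, $\pi_*D$ is nonreduced only if $\Delta$ vanishes on a divisor of degree $2$ over one point of $C^o$. That is two conditions, and such divisors vary in a family of dimension $\leq 1$.

\mni
Let $\mc{Y}_1\subset \mc{A}_1$ be defined by the $M^+$ equations $F^+(D,c^+,w^+)=0$. Let $\mc{Y}_2\subset \mc{A}_2$ be defined by these together with the $M^-$ equations $F^-(D,c^-,w^-)=0$, where $c^-$ is given by \eqref{eq-coupling}. Let $\mc{Y}^o\subset \mc{Y}_2$ be the open subset where the zero divisor $P$ of $t$ has $\pi_*(D+P)$ reduced. On $\mc{Y}^o$, the recursion \eqref{eq-recursion} defines $u^{\pm}$, and we set
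$$
g=u^-\cdot\Delta\lambda(t)^{-1}\cdot u^+.
$$
By Lemma \ref{lem-local}, by \eqref{eq-atS}, and by Lemma \ref{lem-equations}, this is a morphism from $\mc{Y}^o$ to $Z_L$ whose image is the set of sections in general position. It remains to prove that $\mc{Y}_2$ is irreducible and rationally connected, and that $\mc{Y}^o$ is nonempty.

\subsection{The equations of $u^+$}

\mni
Call $D$ \emph{bad} if it does not contain two disjoint good subsets. The bad $D$ have codimension $\geq s$ in $\mc{A}_0$. To see this, fix $j$, and consider $\Delta$ together with $s+1$ disjoint subsets of $D$, each having $\nu$ points of each color. The subsets depend on $(s+1)\nu|\Pi|$ parameters, and they impose the same number of independent conditions on $\Delta$. If $D$ is bad, then at least $s$ of the subsets are not good, and this has codimension $\geq s$ among the parameters.

\mni
Now fix a point of $\mc{A}_0$ where $D$ is not bad. For every $y\in D$, both $D$ and $D\setminus\{y\}$ contain a good subset. By Lemma \ref{lem-robust}, the systems $f_D^+$ and $f^+_{D\setminus\{y\}}$ have rank $\geq s$. By Lemma \ref{lem-RC}, the equations $F^+=0$ define an irreducible, rationally connected variety of codimension $M^+$ in $\bigoplus_y\mf{n}_y^+$. It meets each hyperplane $c_y^+=0$ in codimension $M^+$ of that hyperplane, so it is contained in none of them. Thus the fiber of $\mc{Y}_1$ is nonempty, irreducible of codimension $M^+$, and rationally connected.

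\mni
Every component of $\mc{Y}_1$ has codimension $\leq M^+<s$ in $\mc{A}_1$. So it does not lie over the closure of the bad locus, and by the dimension of the fibers it dominates $\mc{A}_0$. Therefore $\mc{Y}_1$ is irreducible of codimension $M^+$, and it is rationally connected.

\subsection{The equations of $u^-$}

\mni
Again fix a point of $\mc{A}_0$ where $D$ is not bad. Let $A$ be an effective divisor of degree $\leq 2$ on $\wC^o$, possibly zero, supported over a single point of $C^o$. The sections $t$ that restrict to $j$ on $\widetilde{S}$ and vanish on $A$ form an affine space $T_A$, of codimension $\deg A$ in $T_0$. Its translation space is
$$
W_A=H^0(\wC,L(-\widetilde{S}-A)).
$$
For $a\in \bigoplus_y\mf{n}_y^-$, substitute \eqref{eq-coupling} in $F^-$. By Part 2 of Lemma \ref{lem-equations}, this gives polynomials on $T_A$ of degrees $\leq e$, whose leading forms are the pullback of $(f_D^-)_a$ by the evaluation map from $W_A$ to the fibers of $L$ along $D$.

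\mni
Since $\pi$ is injective on $D$, one of the two good subsets $I\subset D$ is disjoint from $A$. Evaluation of $W_A$ along $I$ is surjective. By Lemma \ref{lem-robust}, the leading forms have rank $\geq s$ for all $a$ outside a subset of codimension $\geq s$. The divisors $A$ vary in a family of dimension $\leq 1$. So outside a subset of codimension $\geq s-1$, the rank is $\geq s$ for every $A$ at once. Finally, $c^+\mapsto a$ is an isomorphism between the complements of the coordinate hyperplanes.

\mni
Altogether, there is a closed subset $\mc{B}\subset \mc{A}_1$ of codimension $\geq s-1>M$ such that Lemma \ref{lem-RC} applies to the equations $F^-=0$ on every $T_A$, over every point of $\mc{A}_1\setminus \mc{B}$. Taking $A=0$, the fibers of $\mc{Y}_2$ over $\mc{Y}_1\setminus \mc{B}$ are irreducible of codimension $M^-$ in $T_0$, and they are rationally connected. Every component of $\mc{Y}_2$ has codimension $\leq M$ in $\mc{A}_2$. So it does not lie over $\mc{B}$, and it dominates $\mc{Y}_1$. Therefore $\mc{Y}_2$ is irreducible and rationally connected.

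\mni
Let $Y$ be one of these fibers. It meets $T_A$ in a subset of codimension $\deg A$ in $Y$. If $\pi_*(D+P)$ is nonreduced, then $t$ lies in $T_A$, either for some $A$ of degree $2$, or for one of the finitely many points $A$ over $\pi(D)$. These sets cannot fill $Y$. Thus $\mc{Y}^o$ is nonempty, and Theorem \ref{thm-main} is proved. \qed


\section{Proof of Theorems \ref{thm-RSC} and \ref{thm-Serre}} \label{sec-Serre}

\begin{proof}[Proof of Theorem \ref{thm-RSC}]
Mark the trivial torsor for the constant group, with $\mc{G}_x=G\times \mathrm{Spec}\,\OO_x$ and with $e_x$ an arc extending the given jet. The Dynkin cover is a disjoint union of $r$ copies of $C$. For $L=(L_1,\dots,L_r)$, the variety in Part 1 is $Z_L$, so Theorem \ref{thm-main} applies. On $\PP^1$, the degree determines the invertible sheaf, and this gives Part 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Serre}]
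\textbf{1.}
Both $G$ and $E$ spread out over an affine open $C^o$. Parahoric models exist at the remaining points, by \cite[Section 5]{BT2}, and the points $e_x$ exist by hypothesis. So $E$ has a marking. Let $L$ be a high power of an ample invertible sheaf on $\wC$, defined over $k$. By Theorem \ref{thm-main}, the smooth locus $Z$ of $Z_L$ is geometrically irreducible and rationally connected. Its generic point is a point of $E$ over $k(Z)(C)$.

\mni
\textbf{2.}
The Weil restriction to $k$ of a Severi-Brauer variety over a finite extension is rationally connected, so it has a $k$-point. Thus every finite extension of $k$ has trivial Brauer group, and every residue field $k(x)$ has cohomological dimension $\leq 1$. By a theorem of Bruhat and Tits \cite[Th\'eor\`eme 4.7]{BT3}, over a complete, discretely valued field whose residue field is perfect of cohomological dimension $\leq 1$, every torsor for a simply connected, semisimple group is trivial. So Part 1 applies. The variety $Z$ has a $k$-point, and this is a point $g\in E(K)$.

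\mni
In the marking, we may enlarge $S$ to contain any given finite set, and we may choose the points $e_x$ and the level $N$ arbitrarily. The sets $e_x\mc{K}_x$ form a basis for the topology of $E(K_x)$, and $g$ belongs to $e_x\mc{K}_x$ for every $x\in S$. This proves density.

\mni
\textbf{3.}
Let $K$ be the function field of a surface over an algebraically closed field $k_0$. Let $k$ be the algebraic closure in $K$ of $k_0(f)$, for any nonconstant $f\in K$. Then $k$ is the function field of a $k_0$-curve, and $K$ is the function field of a geometrically connected $k$-curve. Now apply Part 2.
\end{proof}


\section{Proof of Theorem \ref{thm-twist}} \label{sec-twist}

\mni
Let $h$ be the dual Coxeter number, and set $m=2h-3$. Let $F\subset \PP(\mf{g})$ be the projectivized orbit of long root vectors. This is the homogeneous contact manifold of dimension $m$, and its anticanonical bundle is $\OO(h-1)$. For the role of these lines and of $F$ on the wonderful compactification of the adjoint group, see Brion and Fu, \cite{BF}. We glue curves in a fiber of $\ev$ to curves along which the marked point moves, in the manner of \cite{HS} and \cite{dJHS}.

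\begin{lem} \label{lem-lines}
Lines are free. The pointed lines at the identity form an open subset of $\ev^{-1}(1)$ isomorphic to $F$, on which $T_\ev=T_F$ and $\psi=\OO(1)$. The normal bundle of a line is the direct sum of $\OO(1)^{\oplus m}$ and a trivial bundle.
\end{lem}

\begin{proof}
For $[\xi]\in F$, a computation in $\mathbf{SL}_2$ shows that $\exp(\xi/\vp)$ lies in the double coset of $\theta^\vee(\vp)^{-1}$. So $z\mapsto \exp(z\xi)$ extends to an embedding of $\PP^1$ in $G_\theta$ that meets $D$ once, transversally. It is free because it meets the open orbit.

\mni
On the big cell, the invariant volume form equals the character $2\rho$ of the torus times the product of the invariant forms of the three factors. So it has a pole along $D$ of order $\langle 2\rho,\theta^\vee\rangle+1=2h-1$. Thus a line has anticanonical degree $2h-1$, and $\ev$ has relative dimension $m$. The map $F\to \ev^{-1}(1)$, followed by the tangent direction at the marked point, is the inclusion of $F$ in $\PP(\mf{g})$. So this map is an open immersion, and $\psi$ restricts to $\OO(1)$. Also, since the tangent direction map is immersive, the normal bundle $\mc{N}$ of a line has $H^0(\mc{N}(-2))=0$. As $\mc{N}$ is globally generated of degree $m$, it has the stated form.
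\end{proof}

\begin{lem} \label{lem-vertical}
There is a morphism $\PP^1\to F$ of degree $2m$ along which $T_F$ is isomorphic to $\OO(m+1)^{\oplus m}$.
\end{lem}

\begin{proof}
Two general points $[\xi],[\xi']$ of $F$ generate a subalgebra $\mf{sl}_2$. Its nilpotent elements form a conic in $F$ through both points. On this conic, $T_F$ is ample of rank $m$ and degree $2h-2=m+1$. So it equals $\OO(2)\oplus\OO(1)^{\oplus(m-1)}$, with $\OO(2)$ the tangent bundle of the conic. The tangent line at $[\xi]$ is spanned by the bracket of $\xi$ and $\xi'$. As $\xi'$ varies, these lines span the tangent space $[\mf{g},\xi]/\mathbb{C}\xi$ of $F$. Choose conics $\Gamma_1,\dots,\Gamma_m$ through $[\xi]$ with independent tangent lines.

\mni
Attach these at distinct points of a rational curve $\Gamma_0$ that is contracted to $[\xi]$. Since $T_F$ is globally generated, this map has a smoothing with smooth total space, in which $\Gamma_l^2=-1$ for $l\geq 1$. Let $V$ be the pullback of $T_F$, twisted by $\Gamma_1+\dots+\Gamma_m$. It restricts to $\OO(m)^{\oplus m}$ on $\Gamma_0$, and to $\OO(1)\oplus\OO^{\oplus(m-1)}$ on each $\Gamma_l$. Enlarge $V$ by allowing a simple pole along each $\Gamma_l$ in the direction of the subbundle $\OO(1)$. On $\Gamma_l$, the new bundle is an extension of $\OO$ by $\OO^{\oplus(m-1)}$, hence trivial. On $\Gamma_0$, it is $\OO(m+1)^{\oplus m}$, since the $m$ directions are independent. So it descends to the surface obtained by contracting the curves $\Gamma_l$, and its restriction to the special fiber is rigid. The general fiber is the required curve.
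\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-twist}]
Moving the marked point along a fixed line defines a rational curve $H$ in $\mc{M}$. On $H$, the bundle $\psi$ has degree $-2$. The bundle $T_\ev|_H$ is the pushforward from $H\times H$ of the normal bundle of the line, twisted down by the diagonal. By Lemma \ref{lem-lines}, it equals $\OO(-1)^{\oplus m}$.

\mni
Let $B_0\to F\subset \mc{M}$ be the curve of Lemma \ref{lem-vertical}. At $m$ distinct points of $B_0$, attach the corresponding curves $H$ to form a comb $B$. The total degree of $\psi$ on $B$ is $2m-2m=0$. The bundle $T_\ev$ has no cohomology on the teeth. So for a point $p\in B_0$ other than the nodes, and for $0\leq d\leq 2$,
$$
H^1(B,T_\ev(-dp))=H^1\big(B_0,\OO(m+1-m-d)^{\oplus m}\big)=0.
$$
The pullback of $T_{G_\theta}$ by $\ev$ is globally generated on every component of $B$. So it has no $H^1$, even after twisting by $-p$. Thus $B\to \mc{M}$ is unobstructed, and it has a smoothing $\zeta:\PP^1\to \mc{M}$. By semicontinuity, $\zeta^*T_\ev$ is ample and $\ev\circ\zeta$ is free. Since $\zeta^*\psi$ has degree $0$, this is a very twisting scroll.
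\end{proof}


\end{document}
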